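\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assu}[theorem]{Assumption}
\newtheorem{exmp}[theorem]{Example}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\bfC}{\mathbf{C}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\absD}{\lvert\nabla\rvert}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\begin{document}

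\title[Contact problems with arbitrary Coulomb friction]{Existence and
regularity for three-dimensional contact problems with arbitrary Coulomb
friction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{74M10, 74M15, 35J87, 35B65}
\keywords{Signorini problem, Coulomb friction, mixed boundary conditions,
higher integrability}

\begin{abstract}
We solve the static Signorini problem with Coulomb friction for
three-dimensional elastic bodies that are piecewise smooth and isotropic along
the contact surface. The friction coefficient may be any bounded nonnegative
function. The central step extrapolates the natural $L^1$ bound for the contact
pressure to an exponent above $1$.
\end{abstract}
\maketitle

\section{Introduction}

In this paper we prove a gain of integrability for the pressure between an
elastic body and a rigid obstacle. From it we obtain solutions of the
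three-dimensional Signorini problem with Coulomb friction, without any smallness
condition on the friction coefficient.

The problem goes back to Duvaut and Lions \cite{DL}, who left its solvability
open. Energy bounds hold for every friction coefficient, but compactness is
missing. The friction law multiplies the pressure, which is bounded in
$H^{-1/2}$, by the slip, which is bounded in $H^{1/2}$. Weak convergence does
not allow passage to the limit in such a product. Much of the literature
therefore mollifies the pressure or permits penetration, see \cite{KO}.

For the unmodified law, the first existence theorem is due to Ne\v{c}as,
Jaru\v{s}ek and Haslinger \cite{NJH}. It was extended by Jaru\v{s}ek \cite{Jar}
and by Eck and Jaru\v{s}ek \cite{EJ}, see also the monograph \cite{EJK}. These
results require the friction coefficient to stay below a bound that depends on
the material. The work closest to ours is that of Ballard and Iurlano \cite{BI}.
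In two dimensions they prove existence for all friction coefficients if the
material is isotropic, and they give an anisotropic example without solution.
Their proof rests on a property of the Neumann-to-Dirichlet operator which they
establish only in the plane. To our knowledge, existence for large friction in
three dimensions has remained open.

Our framework is as follows. The body is a Lipschitz domain, clamped on a
$2$-set. Apart from a set of finite length, the contact surface is smooth and
the material along it is smooth and isotropic. Elsewhere the elasticity tensor
is merely measurable and may be anisotropic. The friction coefficient is any
nonnegative $L^\infty$ function, and it need not vanish at the edge of the
contact surface. We show that a solution exists and that its pressure is locally
in $L^p$ for some $p>1$ (Theorem~\ref{t-main}). The contact and friction laws
then hold pointwise almost everywhere.

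A similar gain of integrability was obtained by Haller-Dintelmann, Jonsson, Knees and Rehberg
\cite{HJKR}, who build on Gr\"oger \cite{Gro}. An estimate which is evident for
one exponent of integrability survives a small change of that exponent, even if
the coefficients are only measurable. In \cite{HJKR} a common projection turns
the spaces $W^{1,q}_D$ into an interpolation scale, and Sneiberg's theorem
\cite{Sne} carries invertibility from $q=2$ to neighbouring exponents. In
the bulk we apply this result as it stands, which lets us admit
loads of infinite energy. On the contact surface we prove a counterpart. We
regard the unknown direction of friction as a measurable coefficient $b$ and
derive, for the pressure $\lambda$, a linear equation of the form
\begin{equation}\label{e-model}
 \lambda+R\cdot(b\lambda)=h ,
\end{equation}
where $R$ is the vector of Riesz transforms. Since $\lambda\ge0$, the evident
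exponent is now $1$. Sneiberg's theorem cannot be quoted there, because $R$ is
unbounded on $L^1$. So we establish the gain directly, for every $b\in L^\infty$.

To use \eqref{e-model} we need $h$ to be bounded in $L^2$, and this is where
isotropy enters. By the formula of Cerruti, the normal displacement produced by
a tangential point force on a half space is harmonic in the boundary plane away
from that point. The one produced by a pressure is subharmonic. Hence the gap
between body and obstacle is subharmonic up to terms of lower order, however
large the friction forces are. This bounds the gap in $H^1$.

The gain for \eqref{e-model} resembles the reverse H\"older inequality of Fabes
and Stroock \cite{FS} for adjoint solutions of nondivergence equations, and the
higher integrability of measures with values in a cone in \cite{ADHRS}. Its
proof uses two classical devices: a Rellich identity, compare \cite{JK}, and the
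iteration of Rubio de Francia \cite{RdF}. Penalization of the contact condition
is also the approximation used in \cite{EJ}.

The paper is organized as follows. Section~\ref{s-prel} fixes the setting.
Section~\ref{s-extra} contains the estimate for the pressure in a flat model.
In Section~\ref{s-pen} we transfer it to penalized contact problems, and in
Section~\ref{s-ex} we pass to the limit. Section~\ref{s-appl} gives examples,
and Section~\ref{s-rem} lists what remains open.

\section{Notation and preliminaries}\label{s-prel}

All functions are real valued. We write $\calH_k$ for the $k$-dimensional
Hausdorff measure and $z^\pm=\max(\pm z,0)$. Surface integrals are taken with
respect to $\calH_2$.

\begin{assu}\label{a-geo}
$\Omega\subset\R^3$ is a bounded Lipschitz domain with outer unit normal $n$.
The clamped part $D\subset\partial\Omega$ is a nonempty closed $2$-set, that is,
$\calH_2(D\cap B(x,r))$ is comparable to $r^2$ for $x\in D$ and $r\in{]0,1[}$.
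The contact surface $\Gamma\subset\partial\Omega\setminus D$ is relatively open,
and $\partial\Omega$ is of class $C^\infty$ near each point of $\Gamma$. The
edge $\Sigma:=\overline\Gamma\setminus\Gamma$ satisfies $\calH_1(\Sigma)<\infty$.
\end{assu}

\begin{assu}\label{a-mat}
The elasticity tensor $\bfC$ is a bounded measurable function on $\Omega$, whose
values are symmetric, uniformly positive definite maps on the symmetric
$3\times3$ matrices. Near each point of $\Gamma$ it has the form
\[
 \bfC e=2G\Bigl(e+\frac{\nu}{1-2\nu}(\tr e)\,\mathrm{Id}\Bigr),
\]
where $G>0$ and $\nu\in{]-1,\frac12[}$ are $C^\infty$ up to the boundary.
\end{assu}

Let $W^{1,q}_D$ be the closure in $W^{1,q}(\Omega;\R^3)$ of the smooth fields
that vanish near $D$. Let $W^{-1,q}_D$ be the dual of $W^{1,q'}_D$, and put
$V:=W^{1,2}_D$. With $e(u):=\frac12(\nabla u+\nabla u^\top)$ we set
\[
 \langle\calA u,v\rangle:=a(u,v):=\int_\Omega\bfC e(u):e(v).
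\]
By Korn's inequality, $a$ is coercive on $V$. On $\Gamma$ we write
$v_n:=v\cdot n$ and $v_t:=v-v_nn$.

We quote the following result from \cite[Theorem~6.2 and Example~6.5]{HJKR}.

\begin{proposition}\label{p-iso}
There is an open interval $I$ with $2\in I\subset{]\frac32,3[}$ such that
$\calA:W^{1,q}_D\to W^{-1,q}_D$ is a topological isomorphism for all $q\in I$.
\end{proposition}

It has the following local consequence.

\begin{lemma}\label{l-loc}
Let $q_1,q_2\in I$, $u\in W^{1,q_1}_D$ and $\chi\in C^\infty(\R^3)$. If
$\chi\calA u\in W^{-1,q_2}_D$, then $\chi u\in W^{1,q_2}_D$.
\end{lemma}

\begin{proof}
For smooth $v$ vanishing near $D$, the product rule gives
\begin{equation}\label{e-comm}
 a(\chi u,v)=a(u,\chi v)+\int_\Omega\bfC(u\otimes\nabla\chi)^{\mathrm{sym}}:\nabla v
 -\int_\Omega\bfC e(u):(v\otimes\nabla\chi).
\end{equation}
Since $W^{1,3/2}(\Omega)\hookrightarrow L^3(\Omega)$, both integrals are bounded
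by a multiple of $\|v\|_{W^{1,q_2'}}$. So $\calA(\chi u)=\calA\tilde u$ for some
$\tilde u\in W^{1,q_2}_D$. Injectivity for the exponent $\min(q_1,q_2)$ yields
$\chi u=\tilde u$.
\end{proof}

Next we specify the data.

\begin{assu}\label{a-data}
\begin{enumerate}
\item The friction coefficient $\calF\in L^\infty(\Gamma)$ is nonnegative.
\item The initial gap $g$ belongs to $H^1_\loc(\Gamma)$. Slip is measured from a
 given displacement $u^0\in V$ with $u^0_n\le g$ on $\Gamma$.
\item The load $f$ belongs to $W^{-1,q}_D$ for some $q\in I$. There is
 $\chi_0\in C^\infty(\R^3)$, equal to $1$ near $\overline\Gamma$, with
 $\chi_0f\in V'$. Each point of $\Gamma$ has a neighbourhood in which $f$ is a
 volume force of class $L^2$.
\end{enumerate}
\end{assu}

The classical static problem is the case $u^0=0$, $g\ge0$, $q=2$, in which one
may take $\chi_0=1$. Let $\calT$ be the space of Lipschitz fields on
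$\overline\Omega$ that vanish near $D\cup\Sigma$.

\begin{definition}\label{d-sol}
A \emph{solution} consists of a displacement $u\in W^{1,\min(q,2)}_D$ with
$\chi_0u\in V$, a pressure $\lambda\in L^1_\loc(\Gamma)$ and a tangential field
$\tau\in L^1_\loc(\Gamma;\R^3)$ such that
\begin{equation}\label{e-equi}
 a(u,v)=\langle f,v\rangle+\int_\Gamma(\tau-\lambda n)\cdot v,\qquad v\in\calT,
\end{equation}
and such that, almost everywhere on $\Gamma$,
\begin{gather}
 \lambda\ge0,\qquad u_n\le g,\qquad\lambda\,(g-u_n)=0,\label{e-sig}\\
 |\tau|\le\calF\lambda,\qquad
 \tau\cdot(u_t-u^0_t)=-\calF\lambda\,|u_t-u^0_t|.\label{e-cou}
\end{gather}
\end{definition}

\begin{rem}\label{r-dense}
The space $\calT$ is dense in $V$, so no force is hidden on the edge. Indeed, a
compact subset of $\R^3$ of finite length has zero $2$-capacity
\cite[Section~4.7.2]{EG}. Hence there are Lipschitz functions $0\le\eta_k\le1$,
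equal to $1$ near $\Sigma$, which tend to $0$ in $H^1(\R^3)$. For smooth $v$
vanishing near $D$, the fields $(1-\eta_k)v\in\calT$ converge to $v$ in $V$.
\end{rem}

\section{Extrapolation}\label{s-extra}

In this section we work on the torus $\T=\R^2/\mathbb Z^2$. We put
$\absD:=(-\Delta)^{1/2}$ and let its negative powers annihilate constants. The
Riesz transform $R:=\nabla\absD^{-1}$ has norm $1$ on $L^2$ and is bounded on
$L^p$ for $p\in{]1,\infty[}$. It satisfies $R\cdot Rw=-w+\int_\T w$.

The Poisson semigroup $P_t:=e^{-t\absD}$ is positivity preserving. For $w\ge0$
and $0<s\le t$ we have
\begin{equation}\label{e-harn}
 |\nabla_{x,t}P_tw|\le\frac3t\,P_tw,\qquad P_sw\le\frac{t^2}{s^2}\,P_tw .
\end{equation}
The first inequality is the gradient estimate for a nonnegative harmonic
function on a ball of radius $t$ in $\R^3$. The second is read off from the
Poisson kernel $\frac{t}{2\pi}(t^2+|x|^2)^{-3/2}$. For $M\ge0$ we define
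\[
 p(M):=1+\frac1{500\,(1+M^2)} .
\]

The following theorem is our main tool. In its application $Z$ will be the gap,
$Z^-$ the penetration and $\eps$ the penalty parameter.

\begin{theorem}\label{t-flat}
Let $M\ge0$, $K\ge1$ and $\eps>0$. Suppose that $\lambda\in L^2(\T)$,
$\tau\in L^2(\T;\R^2)$ and $Z,r\in H^1(\T)$ satisfy
\begin{equation}\label{e-flat}
 Z=\absD^{-1}\lambda+\absD^{-2}\dive\tau+r
\end{equation}
and, almost everywhere,
\begin{equation}\label{e-cone}
 \lambda\ge0,\qquad|\tau|\le M\lambda,\qquad
 K^{-1}\eps\lambda\le Z^-\le K\eps\lambda .
\end{equation}
Then, with $p=p(2M+4)$ and a constant $C$ depending only on $M$ and $K$,
\[
 \|\nabla Z^+\|_2\le\|\nabla r\|_2,\qquad
 \|\lambda\|_p\le C\bigl(\|\lambda\|_1+\|\nabla r\|_2\bigr).
\]
\end{theorem}

We prepare the proof by two lemmas. The first treats the homogeneous form of
\eqref{e-model}. The second adds a right hand side and the penalty term.

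\begin{lemma}\label{l-gain}
Let $\lambda>0$ and $\tau$ be smooth on $\T$, with $|\tau|\le M\lambda$ and
$\absD\lambda+\dive\tau=0$. Then $\|\lambda\|_p\le2\|\lambda\|_1$ for $p=p(M)$.
\end{lemma}

\begin{proof}
On $\T\times{]0,\infty[}$ put
\[
 \Lambda:=P_t\lambda,\qquad X:=\Lambda^{-1}(-P_t\tau,\Lambda).
\]
In this proof $\nabla$, $\dive$ and $\Delta$ act in all three variables, and
double integrals extend over $\T\times{]0,\infty[}$. The functions $\Lambda$ and
$X$ are smooth up to $t=0$, and $\Lambda\ge\min\lambda>0$. As $t\to\infty$ they
converge to constants, and their derivatives decay exponentially. This justifies
the integrations by parts below. In particular,
\begin{equation}\label{e-green}
 \iint t\,\Delta H=\int_\T H(\cdot,0)-H(\infty)
\end{equation}
for $H=\Lambda^p$ and $H=\Lambda^p|X|^2$.

We have $X_3=1$ and $|X|^2\le1+M^2$. The field $\Lambda X$ has harmonic
components, and it is divergence free by the hypothesis. Therefore
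\begin{equation}\label{e-X}
 \Lambda\Delta X_j=-2\nabla\Lambda\cdot\nabla X_j,\qquad
 |X\cdot\nabla\Lambda|=\Lambda|\dive X|\le2\Lambda|\nabla X| .
\end{equation}
We compare the two finite quantities
\[
 E:=\iint t\,\Lambda^{p-2}|\nabla\Lambda|^2,\qquad
 J:=\iint t\,\Lambda^p|\nabla X|^2 .
\]

\emph{Step 1.} Since $\Delta\Lambda^p=p(p-1)\Lambda^{p-2}|\nabla\Lambda|^2$,
formula \eqref{e-green} gives
\begin{equation}\label{e-step1}
 \|\lambda\|_p^p-\|\lambda\|_1^p=p(p-1)E .
\end{equation}

\emph{Step 2.} By the first identity in \eqref{e-X} and Young's inequality,
\begin{align*}
 \Delta(\Lambda^p|X|^2)
 &=|X|^2\Delta\Lambda^p+4(p-1)\Lambda^{p-1}\sum_jX_j\nabla\Lambda\cdot\nabla X_j
   +2\Lambda^p|\nabla X|^2\\
 &\ge\bigl(p(p-1)-4(p-1)^2\bigr)|X|^2\Lambda^{p-2}|\nabla\Lambda|^2
   +\Lambda^p|\nabla X|^2 .
\end{align*}
The bracket is nonnegative because $p\le\frac43$. So \eqref{e-green} yields
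\begin{equation}\label{e-step2}
 J\le(1+M^2)\|\lambda\|_p^p .
\end{equation}

\emph{Step 3.} Consider the Rellich field
$W:=2(X\cdot\nabla\Lambda)\nabla\Lambda-|\nabla\Lambda|^2X$. As $\Lambda$ is
harmonic,
\[
 \dive W=2\sum_{i,j}\partial_iX_j\,\partial_i\Lambda\,\partial_j\Lambda
 -|\nabla\Lambda|^2\dive X,\qquad
 |\dive W|\le4|\nabla X||\nabla\Lambda|^2 .
\]
Moreover, $W_3=2(X\cdot\nabla\Lambda)\partial_t\Lambda-|\nabla\Lambda|^2$ and
$W\cdot\nabla\Lambda=(X\cdot\nabla\Lambda)|\nabla\Lambda|^2$. The identity
$\iint\dive(t^2\Lambda^{p-2}W)=0$ thus reads
\[
 2E=\iint\Bigl(4t\Lambda^{p-2}(X\cdot\nabla\Lambda)\partial_t\Lambda
 +(p-2)t^2\Lambda^{p-3}(X\cdot\nabla\Lambda)|\nabla\Lambda|^2
 +t^2\Lambda^{p-2}\dive W\Bigr).
\]
By \eqref{e-X} and $t|\nabla\Lambda|\le3\Lambda$, the three terms are at most
$8$, $6$ and $12$ times $t\Lambda^{p-1}|\nabla X||\nabla\Lambda|$, respectively.
Hence $2E\le26\sqrt{EJ}$, that is, $E\le169J$.

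Combining this with \eqref{e-step1} and \eqref{e-step2}, we find
\[
 \|\lambda\|_p^p-\|\lambda\|_1^p\le169\,p(p-1)(1+M^2)\|\lambda\|_p^p
 \le\tfrac12\|\lambda\|_p^p .\qedhere
\]
\end{proof}

\begin{lemma}\label{l-inhom}
Let $\lambda,\tau,h\in L^2$ and $y\in H^1$ satisfy $\lambda\ge0$,
$|\tau|\le M\lambda$, $K^{-1}\eps\lambda\le y\le K\eps\lambda$ and
\begin{equation}\label{e-inhom}
 \absD y+\lambda+R\cdot\tau=h .
\end{equation}
Then $\|\lambda\|_p\le C\|h\|_2$ for $p=p(2M+4)$, where $C$ depends only on $M$
and $K$.
\end{lemma}

\begin{proof}
Integration of \eqref{e-inhom} gives $\int\lambda=\int h$, so we may assume
$h\neq0$. Let $Sw:=|Rw|$ and $\omega:=\sum_{k\ge0}2^{-k}S^k|h|$. Then
\[
 |h|\le\omega,\qquad\|\omega\|_2\le2\|h\|_2,\qquad|R\omega|\le2\omega .
\]
With $t:=6K\eps$ we define the smooth functions
\[
 \lambda_1:=P_t(\lambda+\absD y-h+2\omega),\qquad
 \tau_1:=P_t(\tau+2R\omega).
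\]
By \eqref{e-inhom}, $\lambda_1+R\cdot\tau_1$ equals the constant $2\int\omega$.
Hence $\absD\lambda_1+\dive\tau_1=0$ and
$\int\lambda_1=2\int\omega\le4\|h\|_2$. From \eqref{e-harn} we get
\[
 \bigl|P_t\absD y\bigr|=|\partial_tP_ty|\le\tfrac3tP_ty\le\tfrac12P_t\lambda .
\]
It follows that
\[
 \lambda_1\ge P_t\bigl(\tfrac12\lambda+\omega\bigr)>0,\qquad
 |\tau_1|\le P_t(M\lambda+4\omega)\le(2M+4)\lambda_1 .
\]
Lemma~\ref{l-gain} now shows that
\begin{equation}\label{e-smooth}
 \|P_t\lambda\|_p\le2\|\lambda_1\|_p\le16\|h\|_2 .
\end{equation}

It remains to remove $P_t$. Let $c_p$ be the norm of $\tau\mapsto R\cdot\tau$ on
$L^p$. Equation \eqref{e-inhom} gives
$\bigl\|\absD y\bigr\|_p\le(1+c_pM)\|\lambda\|_p+\|h\|_2$. Put $s:=\delta\eps$
with $\delta:=\bigl(2K(1+c_pM)\bigr)^{-1}$, so that $s\le t$. Using
$\|y-P_sy\|_p\le s\bigl\|\absD y\bigr\|_p$ and \eqref{e-harn}, we obtain
\begin{align*}
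 \|\lambda\|_p\le\frac K\eps\|y\|_p
 &\le K^2\|P_s\lambda\|_p+K\delta\,\bigl\|\absD y\bigr\|_p\\
 &\le K^2\Bigl(\frac{6K}\delta\Bigr)^2\|P_t\lambda\|_p
 +\frac12\|\lambda\|_p+\frac12\|h\|_2 .
\end{align*}
Since $\|\lambda\|_p$ is finite, the claim follows from \eqref{e-smooth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-flat}]
We take the gradient of \eqref{e-flat} and multiply by $\nabla Z^+$. This gives
\[
 \|\nabla Z^+\|_2^2=\int_\T\lambda\,\absD Z^+-\int_\T\tau\cdot\nabla Z^+
 +\int_\T\nabla r\cdot\nabla Z^+ .
\]
By \eqref{e-cone}, $\lambda$ and $\tau$ vanish almost everywhere outside
$\{Z<0\}$. On that set $Z^+$ and $\nabla Z^+$ vanish almost everywhere. So the
second integral is zero, and
\[
 \int_\T\lambda\,\absD Z^+=\lim_{t\to0}\frac1t\int_\T\lambda\,(Z^+-P_tZ^+)\le0 .
\]
This proves $\|\nabla Z^+\|_2\le\|\nabla r\|_2$.

Next we apply $\absD$ to \eqref{e-flat} and insert $Z=Z^+-Z^-$. The result is
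\eqref{e-inhom} with
\[
 y=Z^-,\qquad h=\absD(Z^+-r)+\int_\T\lambda .
\]
As $\|h\|_2\le2\|\nabla r\|_2+\|\lambda\|_1$, Lemma~\ref{l-inhom} completes the
proof.
\end{proof}

\section{The penalized problem}\label{s-pen}

Throughout this section Assumptions~\ref{a-geo}, \ref{a-mat} and \ref{a-data}
hold with $q=2$.

\subsection{Approximate solutions}
For $\eps>0$ and $u\in V$ we define on $\Gamma$
\[
 \lambda_\eps(u):=\frac1\eps(u_n-g)^+,\qquad
 \tau_\eps(u):=-\calF\lambda_\eps(u)\frac{u_t-u^0_t}{|u_t-u^0_t|+\eps},
\]
and $F_\eps(u):=\tau_\eps(u)-\lambda_\eps(u)n$.

\begin{lemma}\label{l-pen}
For every $\eps>0$ there is $u^\eps\in V$ with
\begin{equation}\label{e-pen}
 a(u^\eps,v)=\langle f,v\rangle+\int_\Gamma F_\eps(u^\eps)\cdot v,\qquad v\in V,
\end{equation}
and $\|u^\eps\|_V$ is bounded independently of $\eps$.
\end{lemma}

\begin{proof}
Let $z\in V$. Since $u^0_n\le g$, we have
$\lambda_\eps(u^0+z)\le\eps^{-1}z_n^+$. Consequently,
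\[
 |F_\eps(u^0+z)|\le\eps^{-1}(1+\|\calF\|_\infty)|z|,\qquad
 F_\eps(u^0+z)\cdot z\le0 .
\]
The trace operator $V\to L^2(\Gamma;\R^3)$ is compact. Hence
\[
 Tz:=\calA^{-1}\bigl(f-\calA u^0+F_\eps(u^0+z)\bigr)
\]
defines a continuous and compact map of $V$ into itself. If $z=\theta Tz$ with
$\theta\in[0,1]$, then $a(z,z)\le\theta\langle f-\calA u^0,z\rangle$. This
bounds $z$ independently of $\theta$ and $\eps$. Schaefer's theorem provides a
fixed point $z$, and we put $u^\eps:=u^0+z$.
\end{proof}

We abbreviate $\lambda^\eps:=\lambda_\eps(u^\eps)$,
$\tau^\eps:=\tau_\eps(u^\eps)$ and $F^\eps:=F_\eps(u^\eps)$.

\subsection{Uniform bounds on the contact surface}
To reach the flat model we need standard facts on the traction problem.

\begin{proposition}\label{p-ntd}
Let $U\subset\R^3$ be a bounded $C^\infty$ domain with outer normal $n$, and let
$\bfC$ have the isotropic form of Assumption~\ref{a-mat} with
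$G,\nu\in C^\infty(\overline U)$. Consider
\[
 -\dive\bfC e(w)+w=k\ \text{ in }U,\qquad\bfC e(w)n=F\ \text{ on }\partial U .
\]
\begin{enumerate}
\item For $k\in L^2(U)$ and $F\in H^{-1/2}(\partial U)$ there is a unique weak
 solution $w\in H^1(U)$. If $F\in H^{1/2}(\partial U)$, then
 $\|w\|_{H^2}\le C(\|k\|_{L^2}+\|F\|_{H^{1/2}})$.
\item For $k=0$, the map $\calN:F\mapsto w|_{\partial U}$ is a classical
 pseudodifferential operator of order $-1$. Writing $F=\tau-\lambda n$ with
 $\tau$ tangential, the principal symbol of $F\mapsto-n\cdot\calN F$ is
 \begin{equation}\label{e-symbol}
  (\lambda,\tau)\mapsto c_1\frac{\lambda}{|\xi|}
  -c_2\frac{i\,\xi\cdot\tau}{|\xi|^2},\qquad
  c_1:=\frac{1-\nu}G,\quad c_2:=\frac{1-2\nu}{2G}.
 \end{equation}
\end{enumerate}
\end{proposition}

These statements belong to the theory of elliptic boundary problems, see
\cite[Section~20.1]{Hor} and, for elasticity, \cite{NU}. That theory identifies
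the principal symbol with the multiplier of the tangent half space with frozen
moduli. There, by the formulas of Boussinesq and Cerruti \cite[\S8]{LL}, a point
force $\tau-\lambda n$ at the origin displaces the surface point $x\in\R^2$
inwards by
\[
 \frac1{4\pi G}\Bigl(2(1-\nu)\frac{\lambda}{|x|}
 +(1-2\nu)\frac{\tau\cdot x}{|x|^2}\Bigr).
\]
The Fourier transforms of $1/|x|$ and $x/|x|^2$ are $2\pi/|\xi|$ and
$-2\pi i\xi/|\xi|^2$, which gives \eqref{e-symbol}. Note that $0<c_2<c_1$.

\begin{theorem}\label{t-bounds}
Let $p:=p(2\|\calF\|_\infty+4)$. Then, independently of $\eps$, the functions
$\lambda^\eps$ and $\tau^\eps$ are bounded in $L^p_\loc(\Gamma)$, and
$(g-u^\eps_n)^+$ is bounded in $H^1_\loc(\Gamma)$.
\end{theorem}

\begin{proof}
In this proof `bounded' means bounded independently of $\eps$. Fix
$x_0\in\Gamma$ and a ball $B$ around $x_0$, disjoint from $D$, with the following
properties. The set $\partial\Omega\cap B$ lies in $\Gamma$ and in the domain of
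an isothermal chart. In $\Omega\cap B$ the tensor $\bfC$ is isotropic and smooth
up to the boundary, and $f$ is of class $L^2$. Choose a $C^\infty$ domain
$U\subset\Omega\cap B$ and a smaller ball $B'$ around $x_0$ with
$U\cap B'=\Omega\cap B'$. Let $\chi\in C_c^\infty(B')$ be nonnegative and equal
to $1$ near $x_0$.

\emph{Step 1: localization.} If $v\in H^1(U;\R^3)$, then $\chi v$, extended by
zero, belongs to $V$. So \eqref{e-pen} and Lemma~\ref{l-pen} show that
\begin{equation}\label{e-force}
 \chi F^\eps\ \text{ is bounded in }H^{-1/2}(\partial U).
\end{equation}
Now use \eqref{e-comm}. The field
$H^\eps:=\bfC(u^\eps\otimes\nabla\chi)^{\mathrm{sym}}$ is bounded in $H^1(U)$,
and we integrate the term containing it by parts. We find that $\chi u^\eps$
solves the problem of Proposition~\ref{p-ntd} with a right hand side bounded in
$L^2(U)$ and with the traction $\chi F^\eps+H^\eps n$. Here $H^\eps n$ is
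bounded in $H^{1/2}(\partial U)$. Therefore
\begin{equation}\label{e-rep}
 \chi u^\eps|_{\partial U}=\calN(\chi F^\eps)+\rho^\eps,\qquad
 \rho^\eps\ \text{ bounded in }H^{3/2}(\partial U).
\end{equation}

\emph{Step 2: passage to the torus.} In the isothermal chart the metric is
$\kappa^2|dx|^2$ with a smooth $\kappa>0$. After scaling, we regard the chart
domain as a subset of ${]0,1[}^2\subset\T$. Tangent vectors are identified with
their components in the orthonormal frame
$\kappa^{-1}\partial_1,\kappa^{-1}\partial_2$. We put
\[
 Z:=\chi(g-u^\eps_n),\qquad\lambda:=\kappa c_1\chi\lambda^\eps,\qquad
 \tau:=-\kappa c_2\chi\tau^\eps,
\]
extend these functions by zero to $\T$, and define $r$ by \eqref{e-flat}. We
claim that $r$ is bounded in $H^1(\T)$.

Take smooth cut-off functions $\chi_1,\chi_2$ with compact support in the chart
and in $\partial\Omega\cap B'$, such that $\chi_2=1$ near
$\supp\chi\cap\partial\Omega$ and $\chi_1=1$ near $\supp\chi_2$. By
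\eqref{e-rep},
\[
 Z=\chi g-\chi_1n\cdot\rho^\eps-\chi_1n\cdot\calN(\chi_2\,\chi F^\eps).
\]
A covector with coordinates $\xi$ has the components $\xi/\kappa$ in our frame.
So, by \eqref{e-symbol}, the two operators on $\T$
\[
 (\lambda',\tau')\mapsto-\chi_1n\cdot\calN\bigl(\chi_2(\tau'-\lambda'n)\bigr),
 \qquad
 (\lambda',\tau')\mapsto\absD^{-1}(\kappa c_1\chi_2\lambda')
 -\absD^{-2}\dive(\kappa c_2\chi_2\tau')
\]
have the same principal symbol. Their difference has order $-2$ and maps
$H^{-1/2}$ into $H^{3/2}$. We apply it to $(\chi\lambda^\eps,\chi\tau^\eps)$,
which is bounded in $H^{-1/2}$ by \eqref{e-force}. Since $\chi g\in H^1(\T)$,
the claim follows.

\emph{Step 3: conclusion.} For fixed $\eps$ we have $\lambda,\tau\in L^2$, so
$Z\in H^1(\T)$ by \eqref{e-flat}. Moreover, $\lambda\ge0$,
$|\tau|\le\|\calF\|_\infty\lambda$ because $c_2<c_1$, and
\[
 Z^-=\eps\chi\lambda^\eps=\frac{\eps\lambda}{\kappa c_1}.
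\]
Thus \eqref{e-cone} holds with $M=\|\calF\|_\infty$ and some $K$ independent of
$\eps$. Finally, $\|\lambda\|_1=\int_\T\lambda$ is bounded by \eqref{e-force}.
Theorem~\ref{t-flat} now bounds $\lambda$ in $L^p$ and $\nabla Z^+$ in $L^2$.
The trace theorem bounds $Z^+$ in $L^2$, and
$|\tau^\eps|\le\|\calF\|_\infty\lambda^\eps$. This proves the assertions near
$x_0$.
\end{proof}

\section{Existence and regularity}\label{s-ex}

We come to the main result.

\begin{theorem}\label{t-main}
Let Assumptions~\ref{a-geo}, \ref{a-mat} and \ref{a-data} be satisfied. Then the
contact problem with Coulomb friction has a solution $(u,\lambda,\tau)$ in the
sense of Definition~\ref{d-sol}, with the following properties.
\begin{enumerate}
\item $\lambda$ and $\tau$ belong to $L^p_\loc(\Gamma)$, where $p>1$ depends
 only on $\|\calF\|_\infty$.
\item $u_n\in H^1_\loc(\Gamma)$.
\item $\eta u\in W^{1,q}_D$ for every $\eta\in C^\infty(\R^3)$ that vanishes
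 near $\overline\Gamma$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Step 1: $q\ge2$.} In this case $f\in V'$, so Section~\ref{s-pen} applies.
By Lemma~\ref{l-pen} and Theorem~\ref{t-bounds} there is a sequence $\eps\to0$
along which $u^\eps\rightharpoonup u$ in $V$, the traces converge almost
everywhere on $\Gamma$, and
\[
 \lambda^\eps\rightharpoonup\lambda,\qquad\tau^\eps\rightharpoonup\tau
 \qquad\text{in }L^p\text{ of every compact subset of }\Gamma .
\]
The support of a field $v\in\calT$ meets $\Gamma$ in a compact set. So
\eqref{e-pen} turns into \eqref{e-equi}.

The constraints $\lambda\ge0$, $\tau\cdot n=0$ and $|\tau|\le\calF\lambda$ are
convex and closed, hence they pass to the weak limit. Further,
$(u^\eps_n-g)^+=\eps\lambda^\eps\to0$ in $L^p_\loc(\Gamma)$, which gives
$u_n\le g$. Thus $(g-u^\eps_n)^+\to g-u_n$ almost everywhere, and
Theorem~\ref{t-bounds} yields (2).

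It remains to check the two equalities in \eqref{e-sig} and \eqref{e-cou}. With
$s^\eps:=u^\eps_t-u^0_t$ we have
\begin{equation}\label{e-prod}
 \lambda^\eps(g-u^\eps_n)^+=0,\qquad
 0\le\tau^\eps\cdot s^\eps+\calF\lambda^\eps|s^\eps|\le\eps\calF\lambda^\eps .
\end{equation}
By Egorov's theorem, $\Gamma$ is covered up to a null set by countably many
relatively compact sets on each of which $u$, $u^0$ and $g$ are bounded and
$u^\eps\to u$ uniformly. On such a set, each product in \eqref{e-prod} has one
weakly convergent and one uniformly convergent factor. It therefore converges
weakly to the product of the limits. This proves \eqref{e-sig} and
\eqref{e-cou}.

\emph{Step 2: $q<2$.} By Proposition~\ref{p-iso} there is $w\in W^{1,q}_D$ with
$\calA w=f$, and Lemma~\ref{l-loc} shows that $\chi_0w\in V$. The load
$f':=\calA(\chi_0w)\in V'$ agrees with $f$ near $\overline\Gamma$. So Step~1
provides a solution $(u',\lambda,\tau)$ for $f'$. Put $u:=u'+(1-\chi_0)w$. Then
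$\chi_0u\in V$, $u=u'$ near $\overline\Gamma$, and $\calA u=\calA u'+f-f'$.
Hence $(u,\lambda,\tau)$ is a solution for $f$ with the properties (1) and (2).

\emph{Step 3: proof of (3).} If $v$ is smooth and vanishes near $D$, then
$\eta v$ belongs to $\calT$ and vanishes on $\Gamma$. So \eqref{e-equi} gives
$\eta\calA u=\eta f\in W^{-1,q}_D$, and Lemma~\ref{l-loc} applies.
\end{proof}

When the normal is Lipschitz up to the edge, as in the usual formulation, we
recover the quasi-variational inequality of Duvaut and Lions.

\begin{corollary}\label{c-vi}
Suppose in addition that $q\ge2$ and that $n|_\Gamma$ extends to a Lipschitz
field $\tilde n$ on $\overline\Omega$. Then $\lambda|v|\in L^1(\Gamma)$ and
\eqref{e-equi} holds for all $v\in V$. In particular, $-\lambda$ is the normal
stress of $u$, and
\[
 a(u,v-u)+\int_\Gamma\calF\lambda\,\bigl(|v_t-u^0_t|-|u_t-u^0_t|\bigr)
 \ge\langle f,v-u\rangle
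\]
for all $v\in V$ with $v_n\le g$ on $\Gamma$.
\end{corollary}

\begin{proof}
For $v\in\calT$ we test \eqref{e-equi} with $|v|\tilde n\in\calT$ and obtain
$\int_\Gamma\lambda|v|\le C\|v\|_V$. By Remark~\ref{r-dense} and Fatou's lemma,
this inequality holds on $V$. Since $|\tau|\le\calF\lambda$, both sides of
\eqref{e-equi} are continuous on $V$, so the identity extends to $V$. We test it
with $v-u$. By \eqref{e-sig} and \eqref{e-cou},
\[
 -\lambda(v_n-u_n)=\lambda(g-v_n)\ge0,\qquad
 \tau\cdot(v_t-u_t)\ge\calF\lambda\bigl(|u_t-u^0_t|-|v_t-u^0_t|\bigr),
\]
and the inequality follows.
\end{proof}

\section{Applications}\label{s-appl}

\begin{exmp}
Let $\Omega$ be a homogeneous isotropic Lipschitz polyhedron, clamped on one
face, and let $\Gamma$ be a union of other open faces. Theorem~\ref{t-main}
gives a solution for every constant friction coefficient, every volume force in
$L^2$, and $g=0$, $u^0=0$. If $\Gamma$ is a single face, Corollary~\ref{c-vi}
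applies as well. The same holds for a composite of homogeneous isotropic phases
whose interfaces meet the contact faces in finitely many smooth arcs. One
removes these arcs from $\Gamma$, so that they become part of $\Sigma$.
\end{exmp}

\begin{exmp}
Consider a nonzero bounded force density on a compact smooth arc in
$\overline\Omega\setminus(\overline\Gamma\cup D)$, such as the load exerted by a
knife edge. The arc has zero $2$-capacity, so this load does not belong to $V'$.
However, functions in $W^{1,q'}$ have integrable traces on the arc as soon as
$q'>2$. Thus the load lies in $W^{-1,q}_D$ for all $q<2$. The small gain in
Proposition~\ref{p-iso} is exactly what is needed to include it.
\end{exmp}

\begin{exmp}
The implicit Euler scheme for quasistatic frictional contact consists in solving
the problem of Definition~\ref{d-sol} repeatedly, with $u^0$ the displacement of
the previous step. For loads in $V'$ and a fixed obstacle, each solution is again
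an admissible $u^0$. So the scheme can be carried out for every friction
coefficient and every step size.
\end{exmp}

\section{Concluding remarks}\label{s-rem}

\begin{rem}
\begin{enumerate}
\item We claim no uniqueness. For large friction it fails already in two
 dimensions \cite{Hil}. The quasistatic problem in continuous time and the
 dynamic problem are not treated here.
\item Isotropy is used through the form of \eqref{e-symbol}, which makes the
 friction force enter \eqref{e-flat} as a divergence. The planar example of
 \cite{BI} indicates that some condition on the material is necessary.
\item We assume $C^\infty$ regularity near the points of $\Gamma$ in order to
 quote Proposition~\ref{p-ntd}. The results for small friction in \cite{EJK}
 need only finitely many derivatives and allow anisotropy. We have not
 determined the least smoothness under which Theorem~\ref{t-main} holds.
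\item The value $p(M)$ is not optimal, but the exponent in Lemma~\ref{l-gain}
 must tend to $1$ as $M\to\infty$. For $\alpha\in{]0,1[}$ and $|z|<1$ put
 $\Phi(z):=\bigl(\frac{1+z}{1-z}\bigr)^\alpha$, and evaluate it at
 $z=\varrho e^{2\pi ix_1}$. Then $\lambda=\operatorname{Re}\Phi$ and
 $\tau=(-\operatorname{Im}\Phi,0)$ satisfy the hypotheses of the lemma with
 $M=\tan\frac{\pi\alpha}2$, and $\|\lambda\|_1=1$. However,
 $\|\lambda\|_{1/\alpha}\to\infty$ as $\varrho\to1$.
\end{enumerate}
\end{rem}

\end{document}
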